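\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,array,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem~A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\KK{\mathbb{K}}
\def\kk{\mathbf{k}}
\def\dd{\mathfrak{d}}
\def\Bur{\operatorname{Bur}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}

\title[Normal subgroups of Burau kernels]
{Normal subgroups of Burau kernels: infinite generation from five strands on}
\author{Claude}
\date{Autonomous unpublished manuscript}

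\begin{document}

\begin{abstract}
Let $\Bur_n$ be the kernel of the Burau representation of the braid group $B_n$.
We prove that every non-trivial normal subgroup of $\Bur_n$ has infinite first Betti number.
In particular, $\Bur_5$ is not finitely generated.
This is the case not covered by the theorem of Church--Farb, who treated $\Bur_n$ itself for $n\ge6$ with the help of a computer.
Our proof uses no explicit element of the kernel and works equally modulo any prime.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength\parindent{0pt}
\setlength{\parskip}{5pt}

%=========================================================
\section*{Introduction}
%=========================================================
This paper settles the finite generation problem for the kernel of the Burau representation on five strands.
The answer is a case of a statement on normal subgroups of Burau kernels, which strengthens the result of \cite{CF} for every larger number of strands as well.

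\subsection*{The size of the Burau kernel}
The braid group $B_n$ acts on the first homology of an infinite cyclic cover of the $n$-punctured disk.
This gives the reduced Burau representation
\[
  B_n\longrightarrow \operatorname{GL}_{n-1}(\kk[t^{\pm1}]),
\]
where $\kk$ is $\QQ$ or a prime field $\FF_p$.
We write $\Bur_n(\kk)$ for its kernel and put $\Bur_n=\Bur_n(\QQ)$.
There are two basic questions on this group:
\begin{enumerate}
  \item Is it trivial?
  \item If not, is it finitely generated?
\end{enumerate}
For the first question, five strands turned out to be harder than six or more, and the first non-trivial element of $\Bur_5$ came from a computer search.
We address the second question by an argument which only needs to know that the kernel is non-trivial.

\subsection*{Previous works on Burau kernels}
The closest results known to us are the following.
\begin{itemize}
  \item The group $\Bur_3$ is trivial \cite{MP}. The recent preprint \cite{BBB} gives the same conclusion for $\Bur_4$. We do not use these results.
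  \item The group $\Bur_n$ is non-trivial for $n\ge9$ by Moody \cite{Mo}, for $n\ge6$ by Long--Paton \cite{LP}, and for $n=5$ by Bigelow \cite{Big}.
  \item The group $\Bur_4(\FF_p)$ is non-trivial for $p=2,3$ by Cooper--Long \cite{CL1,CL2}, and for $p=5$ by Gibson--Williamson--Yacobi \cite{GWY}.
  \item Church--Farb \cite{CF} proved that $H_1(\Bur_n;\ZZ)$ has infinite rank for $n\ge6$.
  They introduced a Johnson type homomorphism on $\Bur_n$ and showed that its image has infinite rank, by a computer calculation with explicit braids.
\end{itemize}

\subsection*{Johnson homomorphisms with several variables}
Our main result is the following (cf. Theorem~\ref{thm:final} and Corollary~\ref{cor:five}).

\begin{thm}
Let $n\ge3$ and let $\kk$ be $\QQ$ or $\FF_p$.
\begin{itemize}
  \item If a subgroup $L$ of $\Bur_n(\kk)$ contains a non-trivial normal subgroup of $\Bur_n(\kk)$, then
  \[
     \dim_\kk H_1(L;\kk)=\infty.
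  \]
  In particular, the only finitely generated normal subgroup of $\Bur_n(\kk)$ is the trivial one.
  \item For every $n\ge5$, the group $\Bur_n$ surjects onto a free abelian group of infinite rank.
  In particular, $\Bur_5$ is not finitely generated.
\end{itemize}
\end{thm}

The normal subgroup in the first statement need not be normal in $B_n$.
That statement applies to all finite index subgroups of a non-trivial Burau kernel.
It also shows that the Gassner and Jones representations are faithful if and only if their kernels are finitely generated (Corollary~\ref{cor:others}).

The idea of studying $\Bur_n$ through a Johnson homomorphism of the infinite cyclic cover is due to \cite{CF}.
We use the whole sequence of such homomorphisms, which comes from the classical construction of Andreadakis and Johnson \cite{An,Joh} (cf. \cite{HM} for a general framework).
Every non-trivial element of the kernel is detected by one of them.
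The difficulty is that we know neither which one nor the value it takes, so we have to deal with an arbitrary non-zero value.

We do this by giving each tensor factor of the target its own deck variable.
Over the field of rational functions in these variables, the target is an irreducible representation of $B_n$.
The eigenvalues of an even power of a half twist are monomials, and one of these monomials isolates a part of a Lie bracket that can be analysed by hand.

\subsection*{Contents}
In \S~\ref{sec:Burau}, we recall the Burau representation.
In \S~\ref{sec:Johnson}, we construct the Johnson homomorphisms and relate them to first homology.
In \S~\ref{sec:generic}, we prove that their targets are generically irreducible, and in \S~\ref{sec:bracket} we study brackets.
Theorem~A and its consequences are proved in \S~\ref{sec:final}.
The notations are collected in Table~\ref{table}.

\begin{table}[t]
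\caption{List of notations}\label{table}
\setlength{\extrarowheight}{2pt}
\begin{tabular}{cl}
\hline
$F$ & the free group on $x_1,\dots,x_n$\\
$N$ & the kernel of the exponent sum $\deg\colon F\to\ZZ$\\
$I$ & the augmentation ideal of $\kk[N]$\\
$V$ & the Burau module $H_1(N;\kk)$ over $\Lambda=\kk[t^{\pm1}]$\\
$R_k$, $\KK_k$ & the ring $\kk[t_1^{\pm1},\dots,t_k^{\pm1}]$ and its fraction field\\
$\dd_k$ & the $R_k$-module $\Hom_\Lambda(V,V^{\otimes k})$\\
$\tau_k\colon J_k\to\dd_k$ & the Johnson homomorphisms\\
$G$ & the subgroup $\langle\sigma_1^m,\dots,\sigma_{n-1}^m\rangle$ of $B_n$, for an even $m>0$\\
\hline
\end{tabular}
\end{table}

%=========================================================
\section{The Burau representation}\label{sec:Burau}
%=========================================================
Throughout, $n\ge3$ and $\kk$ is $\QQ$ or $\FF_p$.
Tensor products without a subscript are taken over $\kk$.
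We refer to \cite{Bir} for the standard material in this section.

\subsection{The infinite cyclic cover}
Let $F$ be the free group on $x_1,\dots,x_n$.
The standard generator $\sigma_i$ of $B_n$ acts on $F$ by
\[
  x_i\mapsto x_ix_{i+1}x_i^{-1},\qquad x_{i+1}\mapsto x_i,\qquad x_j\mapsto x_j\quad(j\ne i,i+1).
\]
By Artin's theorem, this action is faithful.
It fixes the boundary word $x_1\cdots x_n$ and preserves the homomorphism $\deg\colon F\to\ZZ$ sending each $x_i$ to $1$.

Let $N=\ker(\deg)$ and $V=H_1(N;\kk)$.
Then $V$ is a module over $\Lambda=\kk[t^{\pm1}]$, where $t$ acts as conjugation by any element of degree one.
It is free, with basis
\[
  \alpha_i=[x_ix_{i+1}^{-1}],\qquad 1\le i\le n-1.
\]

\begin{definition}
The \emph{(reduced) Burau representation} is the $\Lambda$-linear action of $B_n$ on $V$.
Its kernel is denoted by $\Bur_n(\kk)$.
\end{definition}

Explicitly, $\sigma_i(v)=v-f_i(v)\alpha_i$, where $f_i\in\Hom_\Lambda(V,\Lambda)$ is given by
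\begin{equation}\label{eq:Cartan}
  f_i(\alpha_i)=1+t,\qquad f_i(\alpha_{i-1})=-t,\qquad f_i(\alpha_{i+1})=-1,
\end{equation}
and $f_i(\alpha_j)=0$ for $|i-j|>1$.

\subsection{Projectors}
Over the field $\kk(t)$, define rank one idempotents by
\[
  P_i(v)=\frac{f_i(v)}{1+t}\,\alpha_i.
\]
Since $\sigma_i=(1-P_i)-tP_i$, we have
\begin{equation}\label{eq:power}
  \sigma_i^m=(1-P_i)+t^mP_i\qquad\text{for $m$ even}.
\end{equation}

\begin{lemma}\label{lem:proj}
The following hold.
\begin{enumerate}
  \item If $|i-j|=1$, then $P_iP_jP_i=c(t)P_i$, where $c(t)=t/(1+t)^2$ is neither $0$ nor $1$ in $\kk(t)$.
  \item The $P_i$ generate the $\kk(t)$-algebra $\End(V\otimes_\Lambda\kk(t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:Cartan}.
For any $i,j$, the product $P_iP_{i\pm1}\cdots P_j$ over the consecutive indices from $i$ to $j$ is a non-zero multiple of the map $v\mapsto f_j(v)\alpha_i$.
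These maps form a basis of the endomorphism algebra, because
\[
  \det\big(f_i(\alpha_j)\big)=1+t+\dots+t^{n-1}\ne0.\qedhere
\]
\end{proof}

%=========================================================
\section{Johnson homomorphisms of the infinite cyclic cover}\label{sec:Johnson}
%=========================================================
In this section, we attach derivations of the tensor algebra $T(V)=\bigoplus_{k\ge0}V^{\otimes k}$ to the elements of $\Bur_n(\kk)$.

\subsection{Equivariant derivations}
Let $R_k=\kk[t_1^{\pm1},\dots,t_k^{\pm1}]$.
Then $V^{\otimes k}$ is an $R_k$-module, where $t_l$ acts as $t$ on the $l$-th factor.
It is free, with basis the tensors $\alpha_{i_1}\otimes\dots\otimes\alpha_{i_k}$.
We regard it as a $\Lambda$-module by letting $t$ act as
\[
  t_0:=t_1t_2\cdots t_k.
\]

\begin{definition}
Let $\dd_k=\Hom_\Lambda(V,V^{\otimes k})$.
This is a free $R_k$-module of finite rank, on which $B_n$ acts $R_k$-linearly by
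\[
  g\cdot D=g^{\otimes k}\circ D\circ g^{-1}.
\]
\end{definition}

For $D\in\dd_k$ and $1\le l\le j$, let $D_{(l)}\colon V^{\otimes j}\to V^{\otimes(j+k-1)}$ be the map applying $D$ to the $l$-th factor.
The derivation of $T(V)$ extending $D$ is $\sum_lD_{(l)}$.
So the commutator of the derivations given by $D\in\dd_k$ and $E\in\dd_j$ corresponds to
\begin{equation}\label{eq:bracket}
  [D,E]=\sum_{l=1}^{j}D_{(l)}\circ E-\sum_{l=1}^{k}E_{(l)}\circ D\ \in\dd_{j+k-1}.
\end{equation}

\subsection{The filtration}
Let $I$ be the augmentation ideal of $\kk[N]$.
Since $N$ is a free group, the Magnus expansion gives the following classical facts (cf. \cite[Chapter~5]{MKS}).
\begin{itemize}
  \item[(M1)] The map $[x]\mapsto x-1$ identifies $V$ with $I/I^2$. It extends to an isomorphism of graded algebras $T(V)\cong\bigoplus_kI^k/I^{k+1}$, compatible with automorphisms of $N$.
  \item[(M2)] If $x\in N$ and $x-1\in I^k$ for all $k$, then $x=1$.
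\end{itemize}
By (M1), conjugation by $y\in F$ acts on $I^k/I^{k+1}=V^{\otimes k}$ as $t_0^{\deg y}$.

\begin{definition}
For $k\ge1$, let
\[
  J_k=\{g\in B_n\mid g(x)-x\in I^k\text{ for all }x\in N\}.
\]
\end{definition}

This is the kernel of the action of $B_n$ on $\kk[N]/I^k$, hence a normal subgroup.
We have $J_1=B_n$ and $J_2=\Bur_n(\kk)$.
The boundary word allows us to pass from $N$ to the whole of $F$.

\begin{lemma}\label{lem:cocycle}
Let $g\in J_k$.
Then $g(y)y^{-1}-1\in I^k$ for all $y\in F$.
Its class $\varphi(y)\in V^{\otimes k}$ satisfies
\begin{equation}\label{eq:cocycle}
  \varphi(yz)=\varphi(y)+t_0^{\deg y}\varphi(z),\qquad y,z\in F.
\end{equation}
Moreover, $\bigcap_kJ_k=\{1\}$.
\end{lemma}

\begin{proof}
Put $u(y)=g(y)y^{-1}\in N$.
Then $u(yz)=u(y)\cdot yu(z)y^{-1}$.
For $u,u'\in1+I^k$ we have $uu'-1\equiv(u-1)+(u'-1)$ modulo $I^{k+1}$.
So the first assertion for a given $k$ implies \eqref{eq:cocycle} for that $k$.

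We prove the first assertion by induction on $k$, the case $k=1$ being clear.
Suppose that it holds for $k$ and let $g\in J_{k+1}$.
The map $\varphi\colon F\to V^{\otimes k}$ vanishes on $N$.
By \eqref{eq:cocycle}, it takes the same value $w$ on all the $x_i$.
Since $g$ fixes the boundary word, we get
\[
  0=\varphi(x_1\cdots x_n)=(1+t_0+\dots+t_0^{n-1})\,w.
\]
As $V^{\otimes k}$ is free over the domain $R_k$, this forces $w=0$.
So $\varphi=0$, which is the assertion for $k+1$.

Finally, if $g$ lies in every $J_k$, then $g(y)=y$ for all $y\in F$ by (M2).
Hence $g=1$.
\end{proof}

\subsection{The homomorphisms}

\begin{construction}
Let $k\ge2$ and $g\in J_k$.
Regard $g-1$ as a linear operator on $\kk[N]$.
It maps $I$ into $I^k$ and satisfies
\[
  (g-1)(ab)=(g-1)(a)\,g(b)+a\,(g-1)(b).
\]
Hence it maps $I^r$ into $I^{r+k-1}$ for all $r\ge1$.
Since $g$ acts trivially on $T(V)$, the induced maps $V^{\otimes r}\to V^{\otimes(r+k-1)}$ form a derivation.
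We denote its restriction to $V$ by
\[
  \tau_k(g)\colon V\to V^{\otimes k}.
\]
\end{construction}

For $k=2$ this is a form of the homomorphism of \cite{CF}.
We write $[g,h]=ghg^{-1}h^{-1}$ for braids $g,h$.

\begin{proposition}\label{prop:Johnson}
Let $j,k\ge2$.
\begin{enumerate}
  \item The map $\tau_k$ is a group homomorphism $J_k\to\dd_k$ with kernel $J_{k+1}$.
  \item For $b\in B_n$ and $g\in J_k$, we have $\tau_k(bgb^{-1})=b\cdot\tau_k(g)$.
  \item For $g\in J_k$ and $h\in J_j$, we have $[g,h]\in J_{j+k-1}$ and
  \[
    \tau_{j+k-1}([g,h])=[\tau_k(g),\tau_j(h)].
  \]
\end{enumerate}
\end{proposition}

\begin{proof}
With the notation of Lemma~\ref{lem:cocycle}, we have $\tau_k(g)([x])=\varphi(x)$ for $x\in N$.
Formula \eqref{eq:cocycle} gives $\varphi(yxy^{-1})=t_0^{\deg y}\varphi(x)$ for $y\in F$.
So $\tau_k(g)$ is $\Lambda$-linear.
For $g,g'\in J_k$, we have
\[
  gg'-1=(g-1)+(g'-1)+(g-1)(g'-1),
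\]
and the last term maps $I$ into $I^{2k-1}\subset I^{k+1}$.
So $\tau_k$ is a homomorphism.
The description of its kernel and (2) are immediate from the construction.

For (3), use the operator identity
\[
  [g,h]-1=\big((g-1)(h-1)-(h-1)(g-1)\big)\,g^{-1}h^{-1}
\]
and the fact that $g^{-1}h^{-1}$ acts trivially on $V$.
\end{proof}

The next lemma lets us detect infinite first homology at any depth of the filtration.

\begin{lemma}\label{lem:Betti}
Let $L$ be a subgroup of $\Bur_n(\kk)$ with $\dim_\kk H_1(L;\kk)<\infty$.
Then $\tau_r(L\cap J_r)$ spans a finite dimensional $\kk$-subspace of $\dd_r$, for every $r\ge2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:Johnson}, the group $M=L/(L\cap J_{r+1})$ is nilpotent and has a subgroup isomorphic to $A=\tau_r(L\cap J_r)$.
The $s$-th factor of the lower central series of $M$ is a quotient of the $s$-th tensor power, over $\ZZ$, of $M^{\mathrm{ab}}$.

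Suppose that $\kk=\QQ$.
Then $M^{\mathrm{ab}}$ has finite rank, and so does each lower central factor.
Intersecting the lower central series with $A$ shows that $A$ has finite rank.

Suppose that $\kk=\FF_p$.
Each $J_k/J_{k+1}$ with $k\ge2$ is killed by $p$, so $M^{\mathrm{ab}}$ is killed by a power of $p$.
Since $M^{\mathrm{ab}}/pM^{\mathrm{ab}}$ is finite, $M^{\mathrm{ab}}$ is finite.
Hence $M$ and $A$ are finite.
\end{proof}

%=========================================================
\section{Generic irreducibility}\label{sec:generic}
%=========================================================
From now on, we fix an even integer $m>0$ and put
\[
  G=\langle\sigma_1^m,\dots,\sigma_{n-1}^m\rangle\subset B_n.
\]
The case $m=2$ is enough for Theorem~A.

Let $k\ge2$ and let $\KK_k$ be the fraction field of $R_k$.
For $0\le l\le k$, let $V_l=V\otimes_\Lambda\KK_k$, where $t$ acts on $\KK_k$ as $t_l$.
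Then $\dd_k$ embeds in the finite dimensional $\KK_k$-vector space
\[
  \overline{\dd}_k:=\dd_k\otimes_{R_k}\KK_k
  =V_0^*\otimes_{\KK_k}V_1\otimes_{\KK_k}\dots\otimes_{\KK_k}V_k.
\]
Each $t_l$ is transcendental over $\kk$, so the idempotent $P_i$ is defined on each $V_l$.
Denote by $P_i^{(l)}$ the operator it induces on the $l$-th factor of $\overline{\dd}_k$, where we take the transpose for $l=0$.
Operators on different factors commute.

For fixed $i$, the joint eigenspaces of $P_i^{(0)},\dots,P_i^{(k)}$ are indexed by their eigenvalues
\[
  \varepsilon=(\varepsilon_0,\dots,\varepsilon_k)\in\{0,1\}^{k+1}.
\]
By \eqref{eq:power}, the braid $\sigma_i^m$ acts on the $\varepsilon$-eigenspace as multiplication by the monomial
\begin{equation}\label{eq:weight}
  \chi_\varepsilon=\prod_{l=1}^kt_l^{\,m(\varepsilon_l-\varepsilon_0)}.
\end{equation}

\begin{proposition}\label{prop:irr}
For $k\ge2$, the $\KK_k$-linear representation of $G$ on $\overline{\dd}_k$ is irreducible.
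\end{proposition}

\begin{proof}
Let $\mathcal{A}\subset\End(\overline{\dd}_k)$ be the $\KK_k$-algebra generated by $G$.
We show that it contains every $P_i^{(a)}$.

The monomial \eqref{eq:weight} determines all the differences $\varepsilon_a-\varepsilon_b$.
So $P_i^{(a)}-P_i^{(b)}$ is a scalar on each eigenspace of the diagonalizable operator $\sigma_i^m$.
It is therefore a polynomial in $\sigma_i^m$, and lies in $\mathcal{A}$.

Fix $a\in\{0,\dots,k\}$ and $i$.
As $n\ge3$, there is a $j$ with $|i-j|=1$.
As $k\ge2$, there are $b,b'\in\{0,\dots,k\}$ such that $a,b,b'$ are distinct.
Put $P=P_i^{(a)}$ and $Q=P_j^{(a)}$.
Then $\mathcal{A}$ contains
\[
  \big[\,P-P_i^{(b)},\ Q-P_j^{(b')}\,\big]=PQ-QP=PQ(1-P)-(1-P)QP.
\]
Conjugation by $\sigma_i^m$ multiplies one of the last two terms by $t_a^m$ and the other by $t_a^{-m}$.
Hence both terms lie in $\mathcal{A}$.
So does their product, which by Lemma~\ref{lem:proj}(1) is
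\[
  PQ(1-P)QP=\big(c(t_a)-c(t_a)^2\big)P.
\]
The coefficient is non-zero, so $P\in\mathcal{A}$.

By Lemma~\ref{lem:proj}(2), $\mathcal{A}$ now contains the full endomorphism algebra of each tensor factor.
Thus $\mathcal{A}=\End(\overline{\dd}_k)$.
\end{proof}

%=========================================================
\section{Brackets with an invariant subspace}\label{sec:bracket}
%=========================================================
In this section, we show that the brackets of a non-zero derivation with a non-zero $G$-stable space of derivations span an infinite dimensional space over $\kk$.

\subsection{Sums of geometric progressions}

\begin{lemma}\label{lem:geometric}
Let $U$ be a $\KK_r$-vector space and $S$ a finite set of Laurent monomials in $t_1,\dots,t_r$, all with coefficient $1$.
Let $C_\chi\in U$ for $\chi\in S$.
If the vectors
\[
  u_s=\sum_{\chi\in S}\chi^sC_\chi,\qquad s\ge0,
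\]
span a finite dimensional space over $\kk$, then $C_\chi=0$ for every $\chi\ne1$.
\end{lemma}

\begin{proof}
The tuples $(u_s,u_{s+1},\dots,u_{s+|S|-1})$, $s\ge0$, are linearly dependent over $\kk$.
So there is a non-zero polynomial $\psi\in\kk[z]$ such that
\[
  \sum_{\chi\in S}\chi^e\,\psi(\chi)\,C_\chi=0\qquad\text{for }0\le e<|S|.
\]
By the Vandermonde determinant, $\psi(\chi)C_\chi=0$ for all $\chi\in S$.
A monomial $\chi\ne1$ is transcendental over $\kk$, so $\psi(\chi)\ne0$.
\end{proof}

\subsection{The extremal component of a bracket}
We call $g(\alpha_i)\in V$ a \emph{root}, for $g\in G$ and $1\le i\le n-1$.

\begin{lemma}\label{lem:root}
Let $j,k\ge2$, let $D\in\dd_k$ and let $W\subset\dd_j$ be a non-zero $G$-stable $\kk$-subspace.
If $[D,W]$ is finite dimensional over $\kk$, then
\[
  D(\alpha)\in\KK_k\cdot\alpha^{\otimes k}
\]
for every root $\alpha$.
\end{lemma}

\begin{proof}
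Put $r=j+k-1$.
For $1\le l\le j$, define $\mu_l\colon R_j\to R_r$ by
\[
  \mu_l(a)=a(t_1,\dots,t_{l-1},\ t_lt_{l+1}\cdots t_{l+k-1},\ t_{l+k},\dots,t_r).
\]
For $1\le l\le k$, define $\nu_l\colon R_j\to R_r$ by
\[
  \nu_l(a)=a(t_l,t_{l+1},\dots,t_{l+j-1}).
\]
Since $D$ is $\Lambda$-linear, the map $D_{(l)}$ is $\mu_l$-semilinear, and hence so is $E\mapsto D_{(l)}\circ E$.
The map $E\mapsto E_{(l)}\circ D$ is $\nu_l$-semilinear.
The ring homomorphisms $\mu_l$ and $\nu_l$ are injective.
So they, and all these semilinear maps, extend to the fraction fields.

Write $\alpha=g(\alpha_i)$ with $g\in G$, and put $\sigma=g\sigma_i^mg^{-1}\in G$ and $P=gP_ig^{-1}$.
Thus $P$ is an idempotent whose image is the line through $\alpha$.
Any $E\in W$ decomposes in $\overline{\dd}_j$ as $E=\sum_\varepsilon E_\varepsilon$, according to the joint eigenspaces of $P^{(0)},\dots,P^{(j)}$.
Let $\omega=(0,1,\dots,1)$, so that
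\[
  E_\omega=P^{\otimes j}\circ E\circ(1-P).
\]
The $\omega$-eigenspace is non-zero, because $V$ has rank at least two.
By Proposition~\ref{prop:irr}, $W$ spans $\overline{\dd}_j$ over $\KK_j$.
So we can choose $E\in W$ with $E_\omega\ne0$.

By \eqref{eq:bracket} and \eqref{eq:weight}, we have
\begin{equation}\label{eq:expand}
  [D,\sigma^s\cdot E]
  =\sum_\varepsilon\sum_{l=1}^j\mu_l(\chi_\varepsilon)^s\,D_{(l)}\circ E_\varepsilon
  -\sum_\varepsilon\sum_{l=1}^k\nu_l(\chi_\varepsilon)^s\,(E_\varepsilon)_{(l)}\circ D
\end{equation}
for all $s\ge0$.
Consider the monomial $\chi=(t_1\cdots t_r)^m$.
It is not of the form $\nu_l(\chi_\varepsilon)$, since such a monomial involves at most $j<r$ variables.
We have $\mu_l(\chi_\varepsilon)=\chi$ if and only if $\chi_\varepsilon=(t_1\cdots t_j)^m$, that is, if and only if $\varepsilon=\omega$.
The left hand side of \eqref{eq:expand} lies in the finite dimensional space $[D,W]$.
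So Lemma~\ref{lem:geometric} gives
\[
  \sum_{l=1}^jD_{(l)}\circ E_\omega=0.
\]
Evaluate this on a basis vector of $V$ which is not killed by $E_\omega$.
Its image under $E_\omega$ is $a\,\alpha^{\otimes j}$ for some non-zero $a\in\KK_j$.
We obtain
\begin{equation}\label{eq:kill}
  \sum_{l=1}^j\mu_l(a)\ \alpha^{\otimes(l-1)}\otimes D(\alpha)\otimes\alpha^{\otimes(j-l)}=0.
\end{equation}

Let $Y=(1+t)(1-P)$, which is a $\Lambda$-linear endomorphism of $V$.
Its kernel over $\kk(t)$ is the line through $\alpha$.
Write $Y^{(e)}$ for its action on the $e$-th factor of a tensor power.
It remains to show that $Y^{(e)}D(\alpha)=0$ for $1\le e\le k$.

Suppose not, and take the least $e$ with $Y^{(e)}D(\alpha)\ne0$.
Apply $Y^{(e)}$ to \eqref{eq:kill}.
In a summand with $l>e$, the $e$-th factor is $\alpha$, so the summand is killed.
In a summand with $2\le l\le e$, the $e$-th factor is the $(e-l+1)$-th factor of $D(\alpha)$, so the summand is killed by the minimality of $e$.
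We are left with
\[
  \mu_1(a)\ \big(Y^{(e)}D(\alpha)\big)\otimes\alpha^{\otimes(j-1)}=0.
\]
This is impossible, since $\mu_1(a)\ne0$ and $V^{\otimes r}$ is free over $R_r$.
\end{proof}

\subsection{Infinite dimensionality}

\begin{proposition}\label{prop:infinite}
Let $j,k\ge2$, let $D\in\dd_k$ be non-zero and let $W\subset\dd_j$ be a non-zero $G$-stable $\kk$-subspace.
Then $[D,W]$ is infinite dimensional over $\kk$.
In particular, so is $W$.
\end{proposition}

\begin{proof}
Suppose that $[D,W]$ is finite dimensional.
For $1\le i\le n-2$, consider the three roots
\[
  \alpha=\alpha_i,\qquad\beta=\alpha_{i+1},\qquad\gamma=\sigma_i^m(\beta)=\beta+\lambda(t)\alpha.
\]
Here $\lambda(t)=(1-t^m)/(1+t)$ is a non-zero element of $\Lambda$, by \eqref{eq:Cartan} and \eqref{eq:power}.
By Lemma~\ref{lem:root}, there are $c_\alpha,c_\beta,c_\gamma\in\KK_k$ with
\[
  D(\alpha)=c_\alpha\alpha^{\otimes k},\qquad
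  D(\beta)=c_\beta\beta^{\otimes k},\qquad
  D(\gamma)=c_\gamma\gamma^{\otimes k}.
\]
Since $D$ is $\Lambda$-linear, we get
\[
  c_\gamma\gamma^{\otimes k}=c_\beta\beta^{\otimes k}+\lambda(t_0)c_\alpha\alpha^{\otimes k}.
\]
As $k\ge2$, the basis tensor $\alpha\otimes\beta^{\otimes(k-1)}$ does not occur on the right.
Its coefficient on the left is $c_\gamma\lambda(t_1)$.
So $c_\gamma=0$, and then $c_\alpha=c_\beta=0$.
Thus $D$ kills all of $\alpha_1,\dots,\alpha_{n-1}$, which contradicts $D\ne0$.
\end{proof}

%=========================================================
\section{Infinite generation}\label{sec:final}
%=========================================================
\subsection{Final statement}
We prove a slightly more general form of the first part of Theorem~A, which is the case $K=\Bur_n(\kk)$.

\begin{theorem}\label{thm:final}
Let $K$ be a subgroup of $\Bur_n(\kk)$ which is normalized by some non-zero power of each of $\sigma_1,\dots,\sigma_{n-1}$.
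Let $L$ be a subgroup of $\Bur_n(\kk)$ which contains a non-trivial normal subgroup of $K$.
Then $H_1(L;\kk)$ is infinite dimensional.
\end{theorem}

\begin{proof}
Choose the even integer $m$ so that $G$ normalizes $K$.
Let $H\subset L$ be a non-trivial normal subgroup of $K$, and take $h\in H$ with $h\ne1$.
By Lemma~\ref{lem:cocycle}, there is a $k\ge2$ with $h\in J_k\setminus J_{k+1}$.
Then $D=\tau_k(h)$ is non-zero.

For any $g\in G$, we have $ghg^{-1}\in K$, and hence $[h,ghg^{-1}]\in H$.
By Proposition~\ref{prop:Johnson}, this commutator lies in $L\cap J_{2k-1}$, and
\[
  \tau_{2k-1}\big([h,ghg^{-1}]\big)=[D,\,g\cdot D].
\]
So the $\kk$-span of $\tau_{2k-1}(L\cap J_{2k-1})$ contains $[D,W]$, where $W$ is the $\kk$-span of the orbit $G\cdot D$.
This space is infinite dimensional by Proposition~\ref{prop:infinite}.
The theorem now follows from Lemma~\ref{lem:Betti}.
\end{proof}

\subsection{Five strands and other kernels}

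\begin{corollary}\label{cor:five}
For $n\ge5$, the group $\Bur_n$ surjects onto a free abelian group of infinite rank.
\end{corollary}

\begin{proof}
Take $\kk=\QQ$.
The group $\Bur_n$ is non-trivial, by \cite{Big} for $n=5$ and by \cite{LP} for $n\ge6$.
By Lemma~\ref{lem:cocycle}, there is a largest $k\ge2$ with $\Bur_n=J_k$.
The span of $\tau_k(\Bur_n)$ is non-zero and $B_n$-stable.
So it is infinite dimensional by Proposition~\ref{prop:infinite}.

The Magnus expansion of an element of $N$ has integer coefficients.
Hence the coordinates of $\tau_k(g)(\alpha_i)$ in the standard basis of $V^{\otimes k}$ lie in $\ZZ[t_1^{\pm1},\dots,t_k^{\pm1}]$, for all $g\in\Bur_n$ and all $i$.
So $\tau_k(\Bur_n)$ is a subgroup of a free abelian group, and is itself free abelian.
\end{proof}

This completes the proof of Theorem~A.
We record two further consequences.

\begin{corollary}\label{cor:others}
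The following hold.
\begin{enumerate}
  \item The space $H_1(\Bur_n(\FF_p);\FF_p)$ is infinite dimensional for $n\ge5$ and every prime $p$, and for $n=4$ and $p=2,3,5$.
  \item The kernel of the Gassner representation of the pure braid group is either trivial or has infinite first Betti number.
  The same holds for the kernel of the Jones (Temperley--Lieb) representation of $B_n$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), it is enough by Theorem~\ref{thm:final} to know that these groups are non-trivial.
For $n\ge5$ they contain $\Bur_n$, and for $n=4$ this is proved in \cite{CL1,CL2,GWY}.

For (2), putting $t=1$ shows that $\Bur_n$ consists of pure braids.
The Gassner representation specializes to the Burau representation on pure braids \cite{Bir}.
The Jones representation has the reduced Burau representation as a summand \cite{Jon}.
So both kernels are normal subgroups of $\Bur_n$, and Theorem~\ref{thm:final} applies.
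\end{proof}

\subsection{Further study: normal generation}
The infinitely many independent classes found above all come from the conjugates of a single braid.
So Theorem~A does not decide whether $\Bur_n$ is the normal closure in $B_n$ of finitely many elements.
This is equivalent to the finite presentability of the image of the Burau representation, which we do not address here.

\begin{thebibliography}{GWY}

\bibitem[An]{An}
S.~Andreadakis,
On the automorphisms of free groups and free nilpotent groups,
\emph{Proc. London Math. Soc.} (3) 15 (1965), 239--268.

\bibitem[BBB]{BBB}
V.~Bharathram, J.~S.~Birman and T.~E.~Brendle,
The Burau representation of the braid group is faithful for $n=4$,
arXiv:2607.05283.

\bibitem[Big]{Big}
S.~Bigelow,
The Burau representation is not faithful for $n=5$,
\emph{Geom. Topol.} 3 (1999), 397--404.

\bibitem[Bir]{Bir}
J.~S.~Birman,
\emph{Braids, links, and mapping class groups},
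Ann. of Math. Studies 82, Princeton University Press, 1974.

\bibitem[CF]{CF}
T.~Church and B.~Farb,
Infinite generation of the kernels of the Magnus and Burau representations,
\emph{Algebr. Geom. Topol.} 10 (2010), 837--851.

\bibitem[CL1]{CL1}
D.~Cooper and D.~D.~Long,
A presentation for the image of $\mathrm{Burau}(4)\otimes Z_2$,
\emph{Invent. Math.} 127 (1997), 535--570.

\bibitem[CL2]{CL2}
D.~Cooper and D.~D.~Long,
On the Burau representation modulo a small prime,
\emph{Geom. Topol. Monogr.} 1 (1998), 127--138.

\bibitem[GWY]{GWY}
J.~Gibson, G.~Williamson and O.~Yacobi,
4-strand Burau is unfaithful modulo 5,
arXiv:2310.02403.

\bibitem[HM]{HM}
K.~Habiro and G.~Massuyeau,
Generalized Johnson homomorphisms for extended N-series,
\emph{J. Algebra} 510 (2018), 205--258.

\bibitem[Joh]{Joh}
D.~Johnson,
An abelian quotient of the mapping class group $\mathcal{I}_g$,
\emph{Math. Ann.} 249 (1980), 225--242.

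\bibitem[Jon]{Jon}
V.~F.~R.~Jones,
Hecke algebra representations of braid groups and link polynomials,
\emph{Ann. of Math.} 126 (1987), 335--388.

\bibitem[LP]{LP}
D.~D.~Long and M.~Paton,
The Burau representation is not faithful for $n\ge6$,
\emph{Topology} 32 (1993), 439--447.

\bibitem[MKS]{MKS}
W.~Magnus, A.~Karrass and D.~Solitar,
\emph{Combinatorial group theory},
Interscience, New York, 1966.

\bibitem[MP]{MP}
W.~Magnus and A.~Peluso,
On a theorem of V.~I.~Arnol'd,
\emph{Comm. Pure Appl. Math.} 22 (1969), 683--692.

\bibitem[Mo]{Mo}
J.~A.~Moody,
The Burau representation of the braid group $B_n$ is unfaithful for large $n$,
\emph{Bull. Amer. Math. Soc.} 25 (1991), 379--384.

\end{thebibliography}

\end{document}
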